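\documentclass[a4paper,11pt]{article}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[english]{babel}
\theoremstyle{plain}
\newtheorem{Theorem}{Theorem}
\newtheorem{Lemma}{Lemma}
\newtheorem{Definition}{Definition}
\newtheorem{Corollary}{Corollary}
\newtheorem{Proposition}{Proposition}
\usepackage{hyperref}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathbb{P}^1}
\DeclareMathOperator{\err}{err}
\DeclareMathOperator{\adj}{adj}

\title{Genuine multipartite nonlocality of pure states of $n$ qubits}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
Gisin's theorem states that every entangled pure state violates a Bell inequality. It has been conjectured that, likewise, every pure state which is entangled across all bipartitions is genuinely multipartite nonlocal. This is known for three parties, for permutation-symmetric states of qubits, and when several copies of the state are available.

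In this paper the conjecture is proved for all states of any number of qubits, with one copy of the state, projective measurements, and the non-signalling definition of bilocality. The proof loosely resembles the strategy by which Costa and Dalai found a gap in the asymptotic slice rank. For larger local dimensions we obtain the same conclusion only after a local filtering.
\end{abstract}

\section{Introduction}

Gisin \cite{gisin} proved that any entangled pure state of two parties produces correlations with no local hidden variable model, and the result was extended to more parties in \cite{pr,yu}. For three or more parties, however, a Bell violation may be caused by just two of them. Svetlichny \cite{svet} therefore proposed to exclude \emph{bilocal} models, in which the parties split at random into two groups and only the correlations between the groups are local. In the version of this notion that we use, the correlations within each group are arbitrary non-signalling ones \cite{almeida,bancal}. Correlations with no such model are called \emph{genuinely multipartite nonlocal}.

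A pure state which factorizes across some bipartition clearly has a bilocal model. The question is whether this is the only obstruction; a positive answer was conjectured in \cite{bancal} for three parties and in \cite{chen,curchod} for more. Yu and Oh \cite{yuoh} settled the case of three parties. Chen, Yu, Zhang, Lai and Oh \cite{chen} settled that of permutation-symmetric states of $n$ qubits, and Curchod, Almeida and Ac\'in \cite{curchod} gave further examples and numerical evidence. Contreras-Tejada, Palazuelos and de Vicente \cite{contreras} proved the statement for all states when $n-1$ copies are measured jointly. With a single copy, genuine multipartite entanglement can be certified device-independently \cite{zwerger}, and pure states of qubits can be self-tested \cite{selftest}. These last two results only exclude models in which both groups obey quantum theory. To our knowledge, the conjecture has remained open for general states of $n$ qubits for every $n\geq 4$.

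The main result of this paper is a proof for qubits and all $n$. The hypothesis says that a tensor is not a product, while the conclusion must hold uniformly over tensors which may be very degenerate. Costa and Dalai \cite{cd} met the same situation when they showed that a tensor which is not a slice has asymptotic slice rank bounded away from $1$ (see also \cite{cgz}). Their idea is to choose bases and orderings adapted to the tensor, and to look only at the extremal elements of its support. A non-trivial extremal pattern is found in a section of the tensor and is then extended one coordinate at a time, and any pattern that involves all coordinates gives the bound. Our proof loosely resembles this strategy, though we use none of their lemmas. Our sections are $2\times 2$ matrices, our bases are their Schmidt bases ordered by singular value, and the extremal element is the least likely outcome.

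The inequalities for a single section also have precedents. They combine the chained inequalities of Braunstein and Caves \cite{bc}, as used by Barrett, Kent and Pironio \cite{bkp}, with the ladder form of Hardy's argument \cite{boschi}. Testing all bipartitions on one event, through pairs that contain a fixed party, is an idea from \cite{chen,curchod}. There the conditions for the different pairs have to be met simultaneously. Here they are met one after the other, and this is what makes the general case tractable.

Section \ref{Section2} contains the proof. In Section \ref{Section3} we discuss what the method does and does not give in other settings.

\subsection{Notation}
The parties are numbered $0,1,\dots,m$, with $n=m+1\geq 2$. A pure state is a multilinear form $\psi$ on $(\C^2)^{m+1}$ of norm one. It is \emph{genuinely entangled} if it is not the product of two forms on complementary non-empty sets of parties, that is, if it is an irreducible polynomial. Points of $\PP$ are represented by unit vectors of $\C^2$, and $u^\perp$ is the point orthogonal to $u$. A projective measurement is a pair $\{u,u^\perp\}$, and the probability of the outcomes $a_0,\dots,a_m$ is
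$$P(a_0,\dots,a_m)=|\psi(a_0,\dots,a_m)|^2.$$

Let each party $k$ be given a finite non-empty set $\mathcal{A}_k\subset\PP$ closed under $u\mapsto u^\perp$. A \emph{box} is a non-negative function $\beta$ on $\prod_k\mathcal{A}_k$ which sums to $1$ for each choice of measurements and is non-signalling. The latter means that, for each party, $\beta(\dots,u,\dots)+\beta(\dots,u^\perp,\dots)$ does not depend on $u$. Clearly $P$ is a box.

\begin{Definition}
A box is bilocal if it is a convex combination of products $\beta_S\,\beta_{S^c}$, where $\beta_S$ and $\beta_{S^c}$ are boxes on complementary non-empty sets of parties, and $S$ may vary from term to term. A state is genuinely multipartite nonlocal if $P$ is not bilocal for some choice of the sets $\mathcal{A}_k$.
\end{Definition}

\begin{Theorem}\label{thm1}
Every genuinely entangled pure state of $n\geq 2$ qubits is genuinely multipartite nonlocal.
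\end{Theorem}

Party $0$ plays a special role. Let $X=(\PP)^m$ be the set of outcomes of the parties $1,\dots,m$, and let $X_{-l}$ be the product with the factor $l$ omitted. We write $x=(u,y)$ when $x_l=u$ and the other coordinates are $y\in X_{-l}$. For $x\in X$ we set $\beta(x)=\beta(a,x)+\beta(a^\perp,x)$, and
$$N(x)=|\psi(a,x)|^2+|\psi(a^\perp,x)|^2.$$
Neither expression depends on $a$, and $N(x)=P(x)$. The \emph{section} of $\psi$ in direction $l$ at $y$ is the $2\times2$ matrix $M=M_l(y)$ defined by $\psi(a,u,y)=a^{T}Mu$. Thus $N(u,y)=\|Mu\|^2$, and the minimizers of $u\mapsto N(u,y)$ are the eigenvectors of $M^*M$ for its least eigenvalue.

\begin{Definition}
A descent is a sequence $x^0,\dots,x^T\in X$, together with directions $l_1,\dots,l_T\in\{1,\dots,m\}$, such that $x^t$ is obtained from $x^{t-1}$ by replacing the coordinate $l_t$ with a minimizer of $N$, the other coordinates being fixed. It is complete if every direction occurs and $N(x^T)>0$.
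\end{Definition}

Since $N$ does not increase along a descent, all the sections used in a complete descent are invertible. Rescaling $\psi$ does not change its descents, so we will also speak of descents of forms that are not normalized.

The proof has two parts. Proposition \ref{Bell} turns any complete descent into a violated Bell inequality. Proposition \ref{Exists}, which takes most of the work, shows that every irreducible form has a complete descent.

\section{Proof of Theorem \ref{thm1}}\label{Section2}

Fix a direction $l$ and a point $y\in X_{-l}$ at which $M=M_l(y)$ is invertible. A \emph{chain} at $(l,y)$ is a finite sequence $C=(u_0,\dots,u_K)$ of points of $\PP$. Set $b_t=\overline{Mu_t}/\|Mu_t\|$. For a box $\beta$ whose sets of outcomes contain all the points involved, define
$$\err_\beta(C)=\sum_{t=0}^{K-1}\Big(\beta(b_t^\perp,u_t,y)+\beta(b_t,u_{t+1}^\perp,y)\Big).$$

\begin{Lemma}\label{Chains}
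Let $v$ be a minimizer of $u\mapsto N(u,y)$. For every $z\in\PP$ and $\delta>0$ there is a chain $C$ from $v$ to $z$ with $\err_P(C)\leq\delta$.
\end{Lemma}
\begin{proof}
Let $\rho=M^*M$, acting on $\PP$, and let $d(u,w)=|\langle u,w^\perp\rangle|$ for unit vectors. By the choice of $b_t$ we have $P(b_t^\perp,u_t,y)=0$. Moreover, since $\|M\|\leq1$,
$$P(b_t,u_{t+1}^\perp,y)=\frac{|\langle \rho u_t,u_{t+1}^\perp\rangle|^2}{\|Mu_t\|^2}\leq d(\rho u_t,u_{t+1})^2 .$$
If $\rho$ is scalar, we divide a shortest arc from $v$ to $z$ into $K$ equal steps. The error is then at most $K(\pi/2K)^2$, which tends to zero.

Otherwise $\rho$ fixes $v$ and $v^\perp$, while $\rho^{K}u\to v^\perp$ and $\rho^{-K}u\to v$ for every other point $u$. If $z\neq v^\perp$, take $u_t=\rho^{t-K}z$ for $1\leq t\leq K$. Only the first step contributes, and its contribution tends to zero as $K$ grows. If $z=v^\perp$, take $u_1\neq v$ close to $v$, apply $\rho$ until the point is close to $v^\perp$, and end with $v^\perp$. Only the first and the last step contribute, and both can be made arbitrarily small.
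\end{proof}

\begin{Lemma}\label{TwoIneq}
Let $C$ be a chain at $(l,y)$ from $v$ to $z$, and let $\beta$ be a box.
\begin{itemize}
\item[1)] We have $\beta(v,y)\leq\beta(z,y)+\err_\beta(C)$.
\item[2)] If $z=v^\perp$ and $\beta=\beta_S\,\beta_{S^c}$ with $0\in S$ and $l\notin S$, then $\beta(v,y)\leq\err_\beta(C)$.
\end{itemize}
\end{Lemma}
\begin{proof}
We omit $y$ from the notation. By non-signalling,
\begin{align*}
\beta(u_t)&=\beta(b_t^\perp,u_t)+\beta(b_t,u_t)\\
&\leq\beta(b_t^\perp,u_t)+\beta(b_t,u_{t+1}^\perp)+\beta(b_t,u_{t+1})\\
&\leq\beta(b_t^\perp,u_t)+\beta(b_t,u_{t+1}^\perp)+\beta(u_{t+1}).
\end{align*}
Summing over $t$ gives 1).

In case 2) we have $\beta(a,u)=p(a)q(u)$, where $p(a)+p(a^\perp)=\bar p$ and $q(u)+q(u^\perp)=\bar q$ are constants. We may assume $\bar p\bar q>0$. From each measurement of party $0$ and each measurement of party $l$, select one outcome independently, with probabilities $p/\bar p$ and $q/\bar q$ respectively. Then $\beta(a,u)/\bar p\bar q$ is the probability that $a$ and $u$ are both selected, and $\beta(v)/\bar p\bar q$ is the probability that $v$ is selected.

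If $u_0=v$ is selected, then $u_K=v^\perp$ is not. So for some $t$ both $u_t$ and $u_{t+1}^\perp$ are selected. One of $b_t$ and $b_t^\perp$ is selected too, and hence one of the events in $\err_\beta(C)$ occurs. The union bound gives 2).
\end{proof}

Part 2) says that a model which separates $0$ from $l$ almost never produces the least likely outcome of the section. Part 1) says that an event which is almost excluded stays almost excluded after further steps in other directions.

\begin{Proposition}\label{Bell}
A state which has a complete descent is genuinely multipartite nonlocal.
\end{Proposition}
\begin{proof}
Let $x^0,\dots,x^T$ be a complete descent and let $0<\delta<N(x^T)/2T$. For each $t$ write $x^{t-1}=(z_t,y_t)$ and $x^t=(v_t,y_t)$ with $y_t\in X_{-l_t}$. By Lemma \ref{Chains} there are chains at $(l_t,y_t)$, say $C_t$ from $v_t$ to $z_t$ and $C'_t$ from $v_t$ to $v_t^\perp$, each with $\err_P\leq\delta$. Let the sets $\mathcal{A}_k$ consist of the finitely many outcomes involved and of their orthogonal points. We claim that every bilocal box satisfies
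\begin{equation}\label{ineq}
\beta(x^T)\leq\sum_{t=1}^T\big(\err_\beta(C_t)+\err_\beta(C'_t)\big).
\end{equation}
By linearity we may assume $\beta=\beta_S\,\beta_{S^c}$ with $0\in S$. Since every direction occurs, $l_t\notin S$ for some $t$. Applying Lemma \ref{TwoIneq}, first part 1) to the steps after $t$ and then part 2) to step $t$, we get
$$\beta(x^T)\leq\beta(x^t)+\sum_{s>t}\err_\beta(C_s)\leq\err_\beta(C'_t)+\sum_{s>t}\err_\beta(C_s).$$
This proves \eqref{ineq}. For $\beta=P$ the left-hand side of \eqref{ineq} is $N(x^T)$ and the right-hand side is at most $2T\delta<N(x^T)$. So $P$ is not bilocal.
\end{proof}

It remains to construct a complete descent. The difficulty is that a step may end at a point where the next section is singular, so that $N$ drops to zero. We first recall how the sections detect factorizations.

The irreducible factors of a non-zero multilinear form $h$ are multilinear forms on disjoint sets of parties, which we call the \emph{blocks} of $h$. Let $\Delta_{kl}h$ be the determinant of the $2\times2$ matrix of $h$ in the parties $k$ and $l$. It is a polynomial in the variables of the other parties. The following criterion is known (see \cite{sv}).

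\begin{Lemma}\label{Blocks}
We have $\Delta_{kl}h\equiv0$ if and only if $k$ and $l$ lie in different blocks of $h$.
\end{Lemma}
\begin{proof}
If they lie in different blocks, the matrix has rank at most one. Suppose that they lie in the same block, with irreducible factor $h_0$, and that $\Delta_{kl}h\equiv0$. Then $\Delta_{kl}h_0\equiv0$, and so
$$h_0(u,w,y)\,h_0(u',w',y)=h_0(u,w',y)\,h_0(u',w,y)$$
identically. The irreducible polynomial $h_0(u,w,y)$ must divide one of the two factors on the right. This is impossible, because the first does not involve $w$ and the second does not involve $u$.
\end{proof}

From now on $\psi$ is irreducible. Then $\det M_l=\Delta_{0l}\psi$ is a non-zero polynomial for every $l$, and $\psi(e,\cdot)\neq0$ for every $e\in\PP$. We say that $e$ \emph{separates} $l,j\in\{1,\dots,m\}$ if they lie in different blocks of $\psi(e,\cdot)$. By Lemma \ref{Blocks}, this means that $(\Delta_{lj}\psi)(e,\cdot)\equiv0$. Since $\Delta_{lj}\psi$ is non-zero and quadratic in $e$, \emph{at most two points separate a given pair}.

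\begin{Definition}
The graph $G(\psi)$ has vertices $1,\dots,m$. Two distinct vertices are adjacent unless they are separated by both points of an orthonormal basis $\{e,e^\perp\}$.
\end{Definition}

The next lemma shows that the freedom spent in a step in direction $l$ can be recovered from an adjacent direction $j$.

\begin{Lemma}\label{Open}
Let $l$ and $j$ be adjacent in $G(\psi)$ and let $U\subseteq X_{-l}$ be open and non-empty. Consider the points $(v,y)\in X$ such that $y\in U$ and $v$ minimizes $N(\cdot,y)$. Their projections to $X_{-j}$ form a set with non-empty interior.
\end{Lemma}
\begin{proof}
Identify $\PP$ with the unit sphere of $\R^3$ by means of Bloch vectors. Then $N$ is affine in each coordinate. In particular $N(u,y)=\alpha(y)+r(y)\cdot u$, and when $r(y)\neq0$ the minimizer is $\mu(y)=-r(y)/|r(y)|$. Write $y=(s,w)$, where $s$ is the coordinate $j$, so that $r(s,w)=b(w)+A(w)s$ with $b(w)\in\R^3$ and $A(w)$ a real $3\times3$ matrix.

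We first show that the $3\times4$ matrix $(b(w)\,|\,A(w))$ has rank $3$ for some $w$. Suppose not, and fix $w$. There is a unit vector $\nu$ orthogonal to $r(s,w)$ for all $s$. The orthogonal points $u_+,u_-$ with Bloch vectors $\pm\nu$ then satisfy $N(u_+,s,w)=N(u_-,s,w)$ for all $s$. Hence the sections $M_\pm=M_j(u_\pm,w)$ satisfy $M_+^*M_+=M_-^*M_-$, and $M_+=VM_-$ for a unitary matrix $V$. If $a$ is an eigenvector of $V^T$, then $a^TM_+$ is a multiple of $a^TM_-$, that is, $(\Delta_{lj}\psi)(a,w)=0$. Thus, for every $w$, the quadratic form
$$(\Delta_{lj}\psi)(a,w)=c_0(w)a_0^2+c_1(w)a_0a_1+c_2(w)a_1^2$$
vanishes on an orthonormal basis, say $(\xi,\eta)$ and $(-\bar\eta,\bar\xi)$. It is therefore a multiple of $(\eta a_0-\xi a_1)(\bar\xi a_0+\bar\eta a_1)$. Expanding this product, we see that
$$\big(c_0-c_2,\ i(c_0+c_2),\ c_1\big)$$
is a complex multiple of a real vector, for every $w$. The three entries are polynomials in $w$, not all zero. Their ratios are rational functions with real values, and so they are constant by the open mapping theorem. Hence $(\Delta_{lj}\psi)(a,w)=q(a)D(w)$, where $q$ vanishes on an orthonormal basis. This contradicts the adjacency of $l$ and $j$.

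Now let $t_1,t_2$ be orthonormal vectors with $t_1\times t_2=s$, and set
$$J(s,w)=\det\big(b+As,\ At_1,\ At_2\big)=\det A+(\adj(A)\,b)\cdot s .$$
The numbers $\det A$ and the entries of $\adj(A)b$ are, up to sign, the maximal minors of $(b\,|\,A)$. So $J$ is a non-zero real-analytic function on the connected manifold $X_{-l}$, and $J\neq0$ at some point of $U$. At that point $r\neq0$ and the derivative of $\mu$ with respect to $s$ is invertible. Hence $(s,w)\mapsto(\mu(s,w),w)$ is a local diffeomorphism from $X_{-l}$ to $X_{-j}$ there.
\end{proof}

For an orthonormal basis $e_0,e_1$ of party $0$, we write $f=\psi(e_0,\cdot)$ and $g=\psi(e_1,\cdot)$. In the corresponding coordinates,
$$\psi=a_0f+a_1g,\qquad N=|f|^2+|g|^2,$$
and the rows of $M_l(y)$ are $f(\cdot,y)$ and $g(\cdot,y)$.

\begin{Lemma}\label{Connected}
Fix an orthonormal basis $e_0,e_1$. Suppose that one of the following conditions holds:
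\begin{itemize}
\item $m\geq2$ and $G(\psi)$ is connected;
\item $m=1$ and $\|f\|=\|g\|$.
\end{itemize}
Then $\psi$ has a complete descent which ends at a point where $f\neq0$ and $g\neq0$.
\end{Lemma}
\begin{proof}
Let $M$ be an invertible section whose rows are not orthogonal, and let $v$ be an eigenvector of $M^*M$. Then both entries of $Mv$ are non-zero. Indeed, $Mv$ is an eigenvector of $MM^*$, which is not diagonal.

This settles the case $m=1$, unless $f$ and $g$ are orthogonal. In that case $M^*M$ is scalar, every point is a minimizer, and we choose one where $fg\neq0$.

Let $m\geq2$ and choose a walk $l_1,\dots,l_T$ in $G(\psi)$ which visits every vertex. Set $U_1=X_{-l_1}$. Given $U_t$, let $U_{t+1}\subseteq X_{-l_{t+1}}$ be the interior of the set in Lemma \ref{Open}, applied to $l_t$, $l_{t+1}$ and $U_t$. All these sets are non-empty. By construction, for every $y\in U_T$ and every minimizer $v$ of $N(\cdot,y)$, there is a descent with directions $l_1,\dots,l_T$ ending at $(v,y)$.

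It is thus enough to find $y\in U_T$ such that $M_{l_T}(y)$ is invertible and has non-orthogonal rows. The first condition holds on a dense open set. So does the second, unless $\langle f(\cdot,y),g(\cdot,y)\rangle=0$ for all $y$. In that case, by polarization, $\langle f(\cdot,y),g(\cdot,y')\rangle=0$ for all $y,y'$. The vectors $f(\cdot,y)$ then all lie on one line and the vectors $g(\cdot,y')$ on the orthogonal line. So $\{l_T\}$ is a block of both $f$ and $g$, and $l_T$ is an isolated vertex of $G(\psi)$, a contradiction.
\end{proof}

When the graph is not connected, the form has a rigid structure.

\begin{Lemma}\label{Split}
If $G(\psi)$ is not connected, there are an orthonormal basis $e_0,e_1$ and a non-empty proper subset $A$ of $\{1,\dots,m\}$ which is a union of blocks of $f$ and also a union of blocks of $g$.
\end{Lemma}
\begin{proof}
Partition the vertices into non-empty sets $A$ and $B$ with no edges between them. Each pair $l\in A$, $j\in B$ is separated by the two points of an orthonormal basis $E_{lj}$, and by no other point. We have to show that $E_{lj}$ does not depend on the pair.

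Suppose that $E_{lj}\neq E_{lj'}$. These two bases then have no point in common. A point of $E_{lj}$ separates $l,j$ but not $l,j'$, and so it separates $j,j'$. For the same reason the points of $E_{lj'}$ separate $j,j'$. This gives four points separating one pair, which is impossible. Hence $E_{lj}$ does not depend on $j$, and by symmetry it does not depend on $l$.
\end{proof}

We can now treat an arbitrary irreducible form.

\begin{Proposition}\label{Exists}
Every irreducible multilinear form on $(\C^2)^{m+1}$, $m\geq1$, has a complete descent.
\end{Proposition}
\begin{proof}
We use induction on $m$. For $m=1$ the only section is invertible and one step is enough. If $m\geq 2$ and $G(\psi)$ is connected, we apply Lemma \ref{Connected}. Otherwise, fix the basis given by Lemma \ref{Split}. Choose the set $A$ in that lemma minimal under inclusion, and let $B$ be its complement. Then $f=f_Af_B$ and $g=g_Ag_B$. For $s>0$ define
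$$\psi_A^s=a_0f_A+s\,a_1g_A,\qquad \psi_B^s=a_0f_B+s\,a_1g_B .$$
These forms are irreducible, since a factor not involving party $0$ would divide $f$ and $g$, and hence $\psi$.

We claim that $\psi_A^s$ satisfies one of the conditions of Lemma \ref{Connected} for some $s$. If $|A|=1$, take $s=\|f_A\|/\|g_A\|$. Let $|A|\geq2$. A point $(a_0:a_1)$ separates a pair for $\psi_A^s$ if and only if $(a_0:sa_1)$ separates it for $\psi_A^1$. Two points of the form $(1:\tau/s)$ and $(1:\tau'/s)$ are orthogonal only if $\tau\bar\tau'=-s^2$, which holds for at most one $s>0$. The only orthonormal basis containing $(0:1)$ is $\{e_0,e_1\}$. Hence, for all but finitely many $s$, the non-adjacent pairs of $G(\psi_A^s)$ are exactly those separated by both $e_0$ and $e_1$. For such an $s$, a connected component of $G(\psi_A^s)$ is a union of blocks of $f$ and a union of blocks of $g$. By minimality it is the whole of $A$, and the claim follows.

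Fix such an $s$. By Lemma \ref{Connected}, the form $\psi_A^s$ has a complete descent $\mathcal{D}_A$ ending at a point $x_A^*$ where $f_Ag_A\neq0$. Set $s'=|g_A(x_A^*)/f_A(x_A^*)|$. By the inductive hypothesis, $\psi_B^{s'}$ has a complete descent $\mathcal{D}_B$. Let $x_B^0$ be its starting point and $j$ its first direction.

The first step of $\mathcal{D}_B$ overwrites the coordinate $j$, so we may change this coordinate of $x_B^0$ freely. The section used in that step is invertible, and therefore $(f_B:g_B)$ takes every value in $\PP$ as this coordinate varies. We choose it so that $f_B(x_B^0)\neq 0$ and $|g_B(x_B^0)/f_B(x_B^0)|=s$.

Now $N(\cdot,x_B^0)$ is a positive multiple of the function $N$ of $\psi_A^s$, and $N(x_A^*,\cdot)$ is a positive multiple of the function $N$ of $\psi_B^{s'}$. So we may follow $\mathcal{D}_A$ with the coordinates in $B$ fixed at $x_B^0$, and then follow $\mathcal{D}_B$ with the coordinates in $A$ fixed at $x_A^*$. The result is a complete descent of $\psi$.
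\end{proof}

Theorem \ref{thm1} follows from Propositions \ref{Exists} and \ref{Bell}.

\section{On the scope of the method}\label{Section3}

Inequality \eqref{ineq} involves finitely many measurements and is violated strictly. It is therefore also violated by all mixed states sufficiently close to $\psi$. The number of measurements and the size of the violation depend on $\psi$, and we do not claim that two measurements per party are enough, as they are in the tests of \cite{chen,curchod}. Part 1) of Lemma \ref{TwoIneq} uses non-signalling inside the groups, so nothing is claimed about the original definition of \cite{svet}, which allows signalling there.

The starting point of the descent cannot always be taken generic. Consider the GHZ state, for which $f=x_{1,0}x_{2,0}$ and $g=x_{1,1}x_{2,1}$ up to a common constant. A first step in direction $1$ from a point with $|x_{2,0}|\neq|x_{2,1}|$ sends $x_1$ to a basis vector, and the section in direction $2$ is then singular. The choice of $s$ in Proposition \ref{Exists} avoids this by starting from $|x_{2,0}|=|x_{2,1}|$, where every $x_1$ is a minimizer.

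For larger local dimensions, Theorem \ref{thm1} has the following consequence.

\begin{Corollary}
Let $\psi$ be a genuinely entangled pure state of any number of finite-dimensional systems. There are local projections of rank two which map $\psi$ to a non-zero multiple of a genuinely multipartite nonlocal state.
\end{Corollary}
\begin{proof}
For each bipartition $S,S^c$, the polynomial
$$\psi(u)\psi(v)-\psi(u_S,v_{S^c})\,\psi(v_S,u_{S^c})$$
in the tuples of vectors $u=(u_k)$ and $v=(v_k)$ is non-zero, because product vectors span the tensor product and $\psi$ does not factorize across $S$. Choose $u,v$ at which none of these polynomials vanishes, with $u_k,v_k$ independent for every $k$. The restriction of $\psi$ to the planes spanned by the pairs $u_k,v_k$ is genuinely entangled, and Theorem \ref{thm1} applies to it.
\end{proof}

This is weaker than the conjecture in those dimensions, since the correlations are conditioned on the success of the projections. Our proof does not remove the conditioning. When a party has dimension larger than the rank of a section $M$, the point $z$ of Lemma \ref{Chains} may have a component in the kernel of $M$, and the chains constructed there cannot reach it. For four or more parties of larger dimension, we leave the conjecture without filtering open.

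\end{document}
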